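\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm,a4paper]{geometry}
\usepackage[noend]{algorithmic}
\usepackage[ruled]{algorithm}
\usepackage{enumerate}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newcommand{\opt}{\mathrm{opt}}
\newcommand{\cost}{\mathrm{cost}}
\newcommand{\len}{\mathrm{len}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\load}{\mathrm{load}}

\begin{document}

\title{A Constant-Factor Approximation Algorithm for Reordering Buffer Problems on Trees}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In the reordering buffer problem, a server must visit a sequence of requests in a metric space, and it may change their order by means of a buffer of size $k$. The goal is to minimize the distance traveled. A polynomial-time constant-factor approximation was known for the uniform metric. We give one for every tree metric. The algorithm is deterministic and does not enlarge the buffer. This settles the problem with non-uniform switching costs, where the best guarantee was $O(\log\log\log k\gamma)$ for cost ratio $\gamma$, and the problem on a line, where a constant guarantee required quasi-polynomial time. It also gives an $O(\log N)$-approximation for all metrics on $N$ points. The algorithm is built around a primal-dual procedure for knapsack-cover constraints, whose dual solution either pays for the rounding or yields a cutting plane.
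\end{abstract}

\section{Introduction}

An instance of the offline \emph{reordering buffer problem} consists of a metric space, a starting point $o$, requests $1,\ldots,n$ located at points $v_1,\ldots,v_n$, and an integer $k\ge1$. At any moment the buffer holds the first $k$ unserved requests. The server chooses one of them, travels to it, and serves it. A solution is thus an ordering of the requests in which each request $j$ has position at least $j-k+1$. Its cost is the length of the corresponding route from $o$, and $\opt$ denotes the minimum cost. The problem was introduced by R\"acke, Sohler, \& Westermann \cite{RSW}, and it is $NP$-hard already for the uniform metric \cite{AKM,CMSS}.

Avigdor-Elgrabli \& Rabani \cite{AR} found a constant-factor approximation algorithm for the uniform metric. To our knowledge, no such polynomial-time algorithm was known for either of the next two basic cases. One is the weighted star, which models a machine whose setup cost depends on the type of job. The other is the line, which models a disk head. We give a constant-factor approximation algorithm for all tree metrics, and hence for both cases. The constant is very large, and we have not tried to reduce it.

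\paragraph{Our Techniques}
Let the metric be given by a tree $(V,E)$ with positive integer edge lengths. We first recast the problem as one of covering demands over time. A \emph{schedule} $W$ consists of subtrees $W_1,\ldots,W_n$ and \emph{resting vertices} $w_0=o,w_1,\ldots,w_n$ with $w_{t-1},w_t\in W_t$. Its cost is $\cost(W)=\sum_t\len(W_t)$, where $\len$ denotes total edge length. It \emph{serves} request $j$ at the first time $t\ge j$ with $v_j\in W_t$, if there is one. Let $P_W(t)$ be the set of requests $j\le t$ that it has not served by time $t$; these are \emph{pending}. The schedule is \emph{feasible} if $|P_W(t)|\le k-1$ for $t=1,\ldots,n$.

Some feasible schedule costs at most $\opt$: stay at $o$ before time $k$, and make the $i$th move of an optimal solution at time $i+k-1$, as long as this is at most $n$. Conversely, let $W$ be feasible. Walk through each $W_t$ from $w_{t-1}$ to $w_t$, using each edge at most twice, and list the requests as they are served. A request $j$ served at time $t$ is preceded by at least $t-k\ge j-k$ others, so its position is legal. The at most $k-1$ leftover requests can be appended in any order. We append them along a tour of the subtree spanned by $o,v_1,\ldots,v_n$, whose length is at most $\opt$. The resulting solution costs at most
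\begin{equation}\label{eq:convert}
2\,\cost(W)+2\,\opt .
\end{equation}
It therefore suffices to find a feasible schedule of cost $O(\opt)$.

Our starting point is the method that Cheung, Mestre, Shmoys, \& Verschae \cite{CMSV} use for the scheduling problem $1||\sum f_j$. They measure the demand at each time relative to a partial solution, and truncate every contribution at this residual demand, as in the knapsack-cover inequalities of Carr, Fleischer, Leung, \& Phillips \cite{CFLP}. They always raise a dual variable of largest demand, and they finish with a reverse delete. Each surviving job then has a witness time whose demand is no larger, and the nearest witnesses on the left and on the right limit how often a dual variable is charged.

For a schedule $A$, the residual demand in our problem is $D(t)=|P_A(t)|-(k-1)$. By time $t$, every feasible schedule has served at least $D(t)$ requests of $P_A(t)$. We would like to meet these demands by adding detours to $A$. There are three obstacles.

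First, detours share edges and requests, and their benefit fades as $A$ reaches the same requests. We show that the primal-dual method can still cover a constant fraction of every demand. Second, an optimal server may stay far from $A$ and serve a long stream of requests almost for free, which detours cannot imitate. We show that a constant number of well-timed detours per stay suffices, except when that server is close to one vertex that can be computed in advance. Third, covering a constant fraction of what remains would take logarithmically many rounds. We therefore derive $A$ from a fractional solution, in such a way that every round covers a constant fraction of the \emph{initial} demand $D(t)$. If a round is too expensive, its dual variables give a valid inequality that cuts off the fractional solution.

\paragraph{Previous Results}
For weighted stars, Englert \& Westermann \cite{EW} gave an $O(\log k)$-competitive online algorithm. Offline, Im \& Moseley obtained the ratio $O(\log\log k\gamma)$ \cite{IM14} and then $O(\log\log\log k\gamma)$ \cite{IM15}, where $\gamma$ is the ratio of the largest to the smallest weight. The latter paper already uses variants of knapsack-cover inequalities. For the line, Khandekar \& Pandit \cite{KP} gave a constant-factor approximation in quasi-polynomial time, and Gamzu \& Segev \cite{GS} gave an $O(\log N)$-competitive algorithm for $N$ equally spaced points.

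For trees and general metrics, the best guarantees that we know of come from online algorithms. Englert \& R\"acke \cite{ER} achieve $O(\log H+\log k)$ on trees of hop-diameter $H$, and $O(\log N\log k)$ on metrics with $N$ points. Kohler \& R\"acke \cite{KR} achieve $O(\log\Gamma+\min\{\log N,\log k\})$ on metrics of aspect ratio $\Gamma$.

The closest result is that of Barman, Chawla, \& Umboh \cite{BCU}. On trees, they find a solution of cost $O(\opt)$ that uses a buffer of size $4k+1$. This does not give a true approximation, since changing the buffer size by a constant factor can change the optimum by a logarithmic factor, even on a line \cite{Bien}. We take from \cite{BCU} the plan of fixing a route and attaching detours to it. Our second rounding step follows their edge-by-edge hitting of time windows, which is related to the rounding of Becchetti et al.\ \cite{Bec}.

The argument with left and right witnesses goes back to Bar-Noy et al.\ \cite{BarNoy}. Treating small and large items separately is common in capacitated covering; see Chakrabarty, Grant, \& K\"onemann \cite{CGK}. Using a failed rounding as a separation oracle is due to Carr et al.\ \cite{CFLP}.

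\paragraph{Organization of the paper}
Section~\ref{sec:pd} presents the primal-dual algorithm. Section~\ref{sec:shadow} shows how detours can imitate a feasible schedule. Section~\ref{sec:main} combines the two and proves the main theorem, and Section~\ref{sec:other} derives the results for switching costs and general metrics.

\section{A primal-dual algorithm for partial covering}\label{sec:pd}

Fix a schedule $B$, not necessarily feasible. An \emph{extension} of $B$ is a schedule $F$ with the same resting vertices and with $F_t\supseteq B_t$ for all $t$. Its \emph{extra cost} is $\cost(F)-\cost(B)$, and its \emph{gain} at time $t$ is $|P_B(t)\setminus P_F(t)|$. The union of several extensions, taken at each time, is again an extension. Its extra cost is at most the sum of theirs.

Let $B[s,t]$ denote the subtree $B_s\cup\cdots\cup B_t$. If request $j$ is ever pending for $B$, then it is pending during an interval of times $[j,\ell_j]$. For $j\in P_B(t)$, let $\pi_{jt}$ be the path from $B[j,t]$ to $v_j$.

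A \emph{task} is a pair $(I,S)$, where $I$ is a nonempty interval of times and $S$ is a nonempty set of requests that are pending for $B$ throughout $I$. Its \emph{size} is $|S|$, and its cost is
\[
c(I,S)=\len\Big(\bigcup_{j\in S}\pi_{j,\min I}\Big).
\]
This cost is monotone in $S$. The first two lemmas relate tasks to extensions.

\begin{lemma}\label{lem:task}
For every task $(I,S)$, we can find in polynomial time an extension of extra cost at most $c(I,S)$ that serves all of $S$ by time $\min I$. Given $I$, a size $h$, and a set $R$ of requests, we can find in polynomial time a cheapest task $(I,S)$ with $S\subseteq R$ and $|S|=h$, if one exists.
\end{lemma}

\begin{proof}
Let $t=\min I$, and root the tree at a vertex of $B_t$. Each $\pi_{jt}$ then runs downward. Process the requests $j\in S$ in decreasing order. If no edge of $\pi_{jt}$ has been added so far, add this path at a time $s\in[j,t]$ at which $B_s$ contains its top vertex. Otherwise, consider the lowest edge of $\pi_{jt}$ that has been added. It was added for a later request, and hence at a time in $[j,t]$. Add the part of $\pi_{jt}$ below it at that same time. Every request of $S$ is served, and no edge is added twice.

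For the second claim, note that $B[j,t]$ shrinks as $j$ grows. So an edge contributes to $c(I,S)$ exactly when $S$ has a request below it and the edge is not in $B[j,t]$ for the largest such request $j$. A bottom-up dynamic program therefore only needs to record the number of requests chosen in a subtree and the largest of them.
\end{proof}

\begin{lemma}\label{lem:decompose}
For every extension $F$ there is a family of tasks with pairwise disjoint request sets such that their total cost is at most twice the extra cost of $F$, and, for each $t$, the tasks $(I,S)$ with $t\in I$ have total size at least a quarter of the gain of $F$ at $t$.
\end{lemma}

\begin{proof}
Fix a time $s$. Let $j_1,\ldots,j_m$ be the requests of $P_B(s)$ that $F$ serves exactly at time $s$, in nonincreasing order of $\ell_j$. For $t\ge s$, let $a(t)$ be the number of them that lie in $P_B(t)$. For each $r\ge0$ define
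\[
I_r=\{t\ge s:\ 2^{r+1}-1\le a(t)\le 2^{r+2}-2\},\qquad
S_r=\{j_i:\ 2^r\le i<2^{r+1}\}.
\]
Whenever $I_r$ is nonempty, $(I_r,S_r)$ is a task, and we put it in the family. Each $t\ge s$ with $a(t)>0$ lies in some $I_r$, and then $|S_r|=2^r\ge a(t)/4$. Summing over $s$ gives the claim about sizes. The request sets are disjoint because $F$ serves each request at most once.

The paths that define $c(I_r,S_r)$ are parts of the paths from $B_s$ to the requests of $S_r$. Their edges therefore lie in $F_s$ but not in $B_s$. Let $e$ be such an edge, and let $t=\min I_{r'}$ for some $r'\le r-2$. Since $a(t)<2^r$, the schedule $B$ has served all of $S_r$ during $(s,t]$. The subtree $B[s,t]$ thus contains $e$, and $e$ does not contribute to $c(I_{r'},S_{r'})$. Hence each edge of $F_s\setminus B_s$ contributes to at most two of the tasks made for $s$.
\end{proof}

The algorithm receives a set $U$ of times and a demand $d(t)\le|P_B(t)|$ for each $t\in U$. Each demand is a power of two, possibly with negative exponent. The algorithm keeps a dual variable $y_t$ for each $t\in U$. The \emph{load} on a task with interval $I$ and size $h$ is the truncated sum
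\[
\load(I,h)=\sum_{t\in I\cap U}y_t\,\min\{1,h/d(t)\}.
\]

In iteration $i$, the algorithm works on a time $t_i$ and buys a task $(I_i,S_i)$ of size $h_i$ with $t_i\in I_i$. Let $e_i$ be a median of the values $\ell_j$, $j\in S_i$, so that at least half of them are at least $e_i$ and at least half are at most $e_i$. The \emph{span} of the task is $J_i=[\min I_i,e_i]$, which contains $I_i$. Task $i$ \emph{counts} for a time $t\in U$ if
\[
t\in J_i,\qquad\text{and}\qquad d(t_i)=d(t)\ \text{ or }\ h_i\ge d(t).
\]
A family of bought tasks \emph{satisfies} $t$ if its tasks that count for $t$ have total size at least $d(t)$. The procedure is given as Algorithm~\ref{alg:pd}.

\begin{algorithm}[ht]
\caption{\textsc{partial-cover}$(B,U,d)$}\label{alg:pd}
\begin{algorithmic}[1]
\STATE $y\leftarrow0$
\STATE \COMMENT{Growing phase}
\WHILE{some time in $U$ is not satisfied by the bought tasks}
\STATE Among the unsatisfied times of largest demand, let $t$ be the earliest
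\STATE Let $R$ be $P_B(t)$ minus the requests of the bought tasks that count for $t$
\STATE Raise $y_t$ by the least amount, possibly zero, such that some task $(I,S)$ with $t\in I$ and $S\subseteq R$ has $c(I,S)\le\load(I,|S|)$
\STATE Buy that task
\ENDWHILE
\STATE \COMMENT{Pruning phase}
\FOR{each bought task, from last to first}
\STATE Discard it if the other remaining tasks satisfy all of $U$
\ENDFOR
\RETURN $y$ and the union $B'$ of the extensions that Lemma~\ref{lem:task} gives for the remaining tasks
\end{algorithmic}
\end{algorithm}

\subsection{Analysis}

In each iteration, $R$ omits fewer than $d(t)\le|P_B(t)|$ requests of $P_B(t)$, so some task is available. The task bought counts for $t$, and hence there are at most $n^2$ iterations. The increase of $y_t$ is found by applying Lemma~\ref{lem:task} to all pairs $(I,h)$. Each iteration multiplies a common denominator of the dual variables by at most $n^2$, so all numbers have polynomial length. Note also that times of equal demand are treated from left to right.

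\begin{lemma}\label{lem:gain}
The gain of $B'$ at each $t\in U$ is at least $d(t)/4$.
\end{lemma}

\begin{proof}
If task $i$ remains and $t\in J_i$, then $B'$ serves $S_i$ by time $t$, and at least half of $S_i$ lies in $P_B(t)$. So we are done if some remaining task of size at least $d(t)$ counts for $t$. Otherwise, the remaining tasks with $t\in J_i$ and $d(t_i)=d(t)$ have total size at least $d(t)$. We split them into two groups.

The first group consists of those with $t_i\le t$. If $i<i'$ both belong to it, then $t_i\le t_{i'}\le t$. Thus task $i$ counts for $t_{i'}$, and $S_{i'}$ was chosen disjoint from $S_i$. The gain is therefore at least half the total size of this group.

The second group consists of those with $t_i>t$. Here $t\in I_i$, and so $S_i\subseteq P_B(t)$. Let $S_i^-=\{j\in S_i:\ell_j\le e_i\}$, and let $i<i'$ belong to the group. If $t_{i'}\le e_i$, then task $i$ counts for $t_{i'}$, and $S_{i'}$ is disjoint from $S_i$. If $t_{i'}>e_i$, then every $j\in S_{i'}$ has $\ell_j>e_i$. In both cases $S_i^-$ and $S_{i'}^-$ are disjoint. So the gain is also at least half the total size of this group.

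One of the two groups has total size at least $d(t)/2$.
\end{proof}

The next lemma adapts the witness argument of \cite{BarNoy,CMSV}.

\begin{lemma}\label{lem:primal}
The extra cost of $B'$ is at most $14\sum_{t\in U}y_t$.
\end{lemma}

\begin{proof}
Each task costs at most its load at the moment it is bought. Fix an iteration, and let $t$ be the time chosen in it. Let $\mathcal C$ be the set of remaining tasks $i$ with $t\in I_i$ that were bought in this iteration or later. It suffices to prove that
\begin{equation}\label{eq:14}
\sum_{i\in\mathcal C}\min\{1,h_i/d(t)\}\le14 .
\end{equation}

Each $i\in\mathcal C$ survived pruning, so it has a \emph{witness} $\omega_i\in U$. This is a time for which task $i$ counts, and which is not satisfied by the tasks bought before $i$ together with the other remaining tasks. In particular, $\omega_i$ was unsatisfied when $t$ was chosen, and so $d(\omega_i)\le d(t)$. We show that the tasks with $\omega_i\le t$ contribute at most $7$ to \eqref{eq:14}; the case $\omega_i>t$ is symmetric. The span of each such task contains $[\omega_i,t]$.

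Consider first those with $h_i<d(\omega_i)$. They have $d(t_i)=d(\omega_i)$. Group them by this common value $d'$, and take in each group a task whose witness is latest. All other tasks of the group count for this witness, so their total size is less than $d'$. The whole group thus has size less than $2d'$. Summing over the powers of two $d'\le d(t)$ gives a contribution of at most $4$.

Now consider those with $h_i\ge d(\omega_i)$, and list them as $i_1,i_2,\ldots$ in nonincreasing order of witness. The span of $i_{a+1}$ contains $\omega_{i_a}$, but this task does not satisfy $\omega_{i_a}$. Hence
\[
d(\omega_{i_{a+1}})\le h_{i_{a+1}}<d(\omega_{i_a}).
\]
The demands of the witnesses therefore drop by a factor of at least two at each step, and $\sum_{a\ge2}h_{i_a}\le2d(t)$. Task $i_1$ contributes at most $1$, so these tasks contribute at most $3$.
\end{proof}

\begin{lemma}\label{lem:dual}
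Let $F$ be any extension of $B$, and let $U_F$ be the set of times $t\in U$ at which its gain is at least $16d(t)$. Then $\sum_{t\in U_F}y_t$ is at most twice the extra cost of $F$.
\end{lemma}

\begin{proof}
Take the tasks that Lemma~\ref{lem:decompose} gives for $F$. Consider an iteration with time $t$ and set $R$. Call one of these tasks $(I,S)$ \emph{open} if $t\in I$ and $|S\cap R|\ge h$, where $h=\lceil|S|/2\rceil$. Charge each open task $\min\{1,h/d(t)\}$ times the increase of $y_t$.

When $(I,S)$ is open, the algorithm may buy a task with interval $I$ and size $h$ whose cost is at most $c(I,S)$. So $\load(I,h)\le c(I,S)$ holds after every iteration in which $(I,S)$ receives a positive charge. Its total charge is therefore at most $c(I,S)$.

Suppose that $t\in U_F$. The tasks with $t\in I$ have disjoint request sets of total size at least $4d(t)$. Since $|P_B(t)\setminus R|<d(t)$, those that are not open have total size less than $2d(t)$. The values $h$ of the open tasks thus sum to at least $d(t)$, and their charges sum to at least the increase of $y_t$. The lemma now follows from the cost bound in Lemma~\ref{lem:decompose}.
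\end{proof}

\section{Imitating a feasible schedule}\label{sec:shadow}

Lemma~\ref{lem:dual} compares the dual solution with extensions, but an optimal schedule need not extend ours. This section closes that gap. Fix a schedule $A$ with resting vertices $b_0,\ldots,b_n$. The \emph{zone} of a vertex $v$ at time $t$ is
\[
Z_t(v)=\{u\in V:\ \dist(u,v)<\dist(b_t,v)/10\}.
\]
A schedule $W$ with resting vertices $w_t$ \emph{reaches} a request $j\le t$ at time $t$ if it has served $j$ by then or if $w_t\in Z_t(v_j)$.

For each time $t$ with $D(t)=|P_A(t)|-(k-1)>0$, let $\Delta(t)=D(t)/80$. Let $m_t$ be a centroid of the requests $t+1,\ldots,t+\lceil\Delta(t)\rceil$, that is, a vertex whose removal leaves no component with more than half of them. Every subtree that holds more than half of these requests contains $m_t$. If $t+\lceil\Delta(t)\rceil>n$, put $m_t=o$. Finally, let $\alpha=4300$.

\begin{lemma}\label{lem:shadow}
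For every feasible schedule $W$ there is an extension $F$ of $A$, of extra cost at most $\alpha(\cost(A)+\cost(W))$, such that the following hold at every time $t$.
\begin{enumerate}[(i)]
\item If $W$ serves $j$ by time $t$ and $w_t\notin Z_t(v_j)$, then $F$ serves $j$ by time $t$.
\item Let $D(t)>0$, and let $X\subseteq P_A(t)$ with $|X|\le D(t)$. Suppose that $w_t\notin Z_t(m_t)$ and that $W$ reaches at most $D(t)-2\Delta(t)$ requests of $X$ at time $t$. Then $F$ serves at least $\Delta(t)$ requests of $P_A(t)\setminus X$ by time $t$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\Lambda=\cost(A)+\cost(W)$. We define \emph{checkpoints} $0=c_0<c_1<\cdots$. Given $c_i$, let $r_i=\dist(b_{c_i},w_{c_i})$, and let $c_{i+1}$ be the first time $t>c_i$ with
\[
\sum_{c_i<s\le t}\big(\len(A_s)+\len(W_s)\big)\ge r_i/11 .
\]
If there is no such time, put $c_{i+1}=n+1$ and stop. The last $r_i$ is at most $\Lambda$, because both schedules start at $o$. The others sum to at most $11\Lambda$, so $\sum_ir_i\le12\Lambda$.

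\emph{Episode} $i$ consists of the times strictly between $c_i$ and $c_{i+1}$. Episode $0$ is empty, since $r_0=0$. Let $Q_i$ be the subtree formed by $w_{c_i}$ and the trees $W_s$ with $s$ in episode $i$. If $t$ lies in episode $i$, then every $v\in Q_i$ is at distance less than $r_i/11$ from $w_t$, and at distance more than $10r_i/11$ from every vertex of $A_t$. Hence
\begin{equation}\label{eq:episode}
A_t\cap Q_i=\emptyset,\qquad\text{and}\qquad w_t\in Z_t(v)\ \text{ for all }v\in Q_i .
\end{equation}

\emph{Construction of $F$.} At each checkpoint $c=c_i$ with $1\le c\le n$, add to $A_c$ the path from $b_c$ to $w_c$ and the trees $Q_{i-1}$, $W_c$, and $Q_i$. The result is connected. These additions cost at most $12\Lambda+2\,\cost(W)\le14\Lambda$ in total.

Next consider a nonempty episode $i$ with last time $e$. For $c_i\le s\le e$, define
\[
a(s)=|\{j\in(c_i,s]:v_j\in Q_i\}|,\qquad
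\varphi(s)=|\{j\in(s,e]:v_j\notin Q_i\}|,\qquad
\psi(s)=e-s .
\]
The function $a$ is nondecreasing, while $\varphi$ and $\psi$ are nonincreasing and vanish at $e$. For each $g\in\{\varphi,\psi\}$ and each $q\in\{1,\ldots,162\}$, make a \emph{sweep} at the first time $s$ of the episode with $a(s)\ge q\,g(s)$. The sweep adds to $A_s$ the tree $Q_i$ and the path from $b_s$ to $w_{c_i}$, at a cost of at most $12r_i/11$. The extra cost of $F$ is thus at most $(14+324\cdot\frac{12}{11}\cdot12)\Lambda\le\alpha\Lambda$.

\emph{Proof of (i).} By construction, a request that $W$ has served by some checkpoint has also been served by $F$ by that checkpoint. The only other possibility is that $t$ lies in an episode $i$ and $W$ serves $j$ during this episode. Then $v_j\in Q_i$, and \eqref{eq:episode} gives $w_t\in Z_t(v_j)$, which is excluded.

\emph{Proof of (ii).} Write $D=D(t)$ and $\Delta=\Delta(t)$. Since $W$ is feasible, it serves at least $D$ requests of $P_A(t)$ by time $t$, and at least $2\Delta$ of them lie outside $X$. This settles the case in which $t$ is a checkpoint.

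So let $t$ lie in episode $i$, with last time $e$. Let $Y$ consist of the requests of $P_A(t)$ that $W$ has served by time $t$ or that are located in $Q_i$. During the episode, $W$ stays inside $Q_i$. Hence the requests of $P_A(t)\setminus Y$, and the requests counted by $\varphi(t)$, are all pending for $W$ at time $e$. Feasibility gives $|Y|\ge D+\varphi(t)$. By \eqref{eq:episode}, $W$ reaches all of $Y$ at time $t$, so
\[
|Y\setminus X|\ge2\Delta+\varphi(t).
\]

Let $s$ be the time of the last sweep in $(c_i,t]$, or $s=c_i$ if there is none. Put $u=a(t)-a(s)$. By time $t$, the extension $F$ serves all of $Y$ except for at most $u$ requests. Indeed, those outside $Q_i$ are served by time $c_i$, and those in $Q_i$ with index at most $s$ are served by time $s$. Moreover, the $a(s)$ requests counted by $a$ are served by $F$, and they lie in $P_A(t)$ by \eqref{eq:episode}. At most $D=80\Delta$ of them belong to $X$. Consequently (ii) holds unless
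\begin{equation}\label{eq:fail}
u>\varphi(t)+\Delta\qquad\text{and}\qquad a(s)<81\Delta .
\end{equation}

We claim that, for each $g\in\{\varphi,\psi\}$,
\begin{equation}\label{eq:sweep}
u<g(t)\qquad\text{or}\qquad a(s)\ge162\,g(s).
\end{equation}
If $a(t)\ge q\,g(t)$ with $1\le q\le162$, then the sweep for $g$ and $q$ occurs no later than $s$. Monotonicity then gives $a(s)\ge q\,g(s)\ge q\,g(t)$. If this applies to $q=162$, the second alternative holds. Otherwise $g(t)>0$, and with $q=\lfloor a(t)/g(t)\rfloor$ we get $a(s)\ge q\,g(t)>a(t)-g(t)$, also when $q=0$. This proves the claim.

Now assume \eqref{eq:fail}. For $g=\varphi$, the first alternative of \eqref{eq:sweep} fails, so $\varphi(t)\le\varphi(s)<\Delta/2$. For $g=\psi$, we have $\psi(s)\ge t-s\ge u>\Delta$. So the second alternative fails, and $e-t>u>\Delta$. Thus the next $\lceil\Delta\rceil$ requests after $t$ all arrive during the episode, and more than half of them lie in $Q_i$. It follows that $m_t\in Q_i$. By \eqref{eq:episode} we get $w_t\in Z_t(m_t)$, a contradiction.
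\end{proof}

\section{A constant-factor approximation algorithm}\label{sec:main}

Let $L$ be a guess for the optimum. We use variables $p_t(u)$ and $z_{jt}(u)$ for $1\le j\le t\le n$ and $u\in V$. A schedule $W$ corresponds to the 0-1 vector in which $p_t(u)=1$ exactly when $w_t=u$, and $z_{jt}(u)=1$ exactly when $w_t=u$ and $W$ has served $j$ by time $t$. Let $K_L$ be the convex hull of the vectors of the feasible schedules of cost at most $L$.

We describe a procedure that takes a rational point $(p,z)$. It returns either a feasible schedule of cost $O(L)$, or an inequality that is valid for $K_L$ and violated by $(p,z)$.

Let $p_0$ be the unit mass at $o$, and let $V_e$ be one side of the edge $e$. The procedure first checks that $z\ge0$, that each $p_t$ is a probability vector, and that
\begin{equation}\label{eq:transport}
\sum_{t=1}^n\theta_t\le L,\qquad\text{where}\quad
\theta_t=\sum_{e\in E}\len(e)\,\big|p_t(V_e)-p_{t-1}(V_e)\big| .
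\end{equation}
These convex conditions hold on $K_L$, since $\theta_t=\dist(w_{t-1},w_t)$ for a schedule. If one fails, we return a violated linear inequality; for \eqref{eq:transport} it is obtained by fixing the signs. Recall that, on a tree, $\theta_t$ is the minimum cost of transporting $p_{t-1}$ to $p_t$. The rest of the procedure has three steps.

\paragraph{Step 1: the resting vertices.}
For $v\in V$, let
\[
\Phi_t(v)=\min\Big\{\sum_{u}\mu(u)\,\dist(u,v):\ 0\le\mu\le p_t,\ \mu(V)=2/5\Big\}.
\]
Put $b_0=o$, and let $b_t$ be a vertex $v$ that minimizes $\Phi_t(v)+\dist(v,b_{t-1})/50$. Let $M$ be the schedule in which $M_t$ is the path from $b_{t-1}$ to $b_t$. All schedules built below extend $M$, so they all have the same zones.

\paragraph{Step 2: the base schedule.}
Consider the linear functions
\[
\zeta_{jt}=\sum_{u\notin Z_t(v_j)}z_{jt}(u).
\]
If $\zeta_{jt}\ge1/20$ at the given point for some $t$, let $\delta_j$ be the first such $t$, and give request $j$ the \emph{window} $[j,\delta_j]$. For such a request, let $\pi_j$ be the directed path from $M[j,\delta_j]$ to $v_j$.

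We choose a set $T_e$ of times for each directed edge $e=(u,v)$. The \emph{predecessors} of $e$ are the edges $(u',u)$ with $u'\ne v$. This relation is acyclic, so we can treat each edge after its predecessors. The candidates for $e$ are the times $t$ with $u\in M_t$, together with the times in $T_{e'}$ for its predecessors $e'$. By induction, they meet the window of every $j$ with $e\in\pi_j$. Let $T_e$ be an inclusion-wise minimal set of candidates that meets all these windows. Let $A_t$ consist of $M_t$ and the edges $e$ with $t\in T_e$.

By minimality, each $t\in T_e$ has a request $j(e,t)$ whose path contains $e$ and whose window meets $T_e$ only in $t$. We test the inequality
\begin{equation}\label{eq:cutA}
\sum_e\sum_{t\in T_e}\len(e)\,\zeta_{j(e,t),\,\delta_{j(e,t)}}\le4\alpha\,(\cost(M)+L),
\end{equation}
and return it if it is violated.

\paragraph{Step 3: the residual demands.}
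Define $D(t)$, $\Delta(t)$, and $m_t$ from $A$ as in Section~\ref{sec:shadow}. They stay fixed from now on. When $D(t)>0$, let $d(t)$ be the largest power of two that is at most $\Delta(t)/16$.

We enlarge a schedule $B$ in rounds, starting from $B=A$. In each round, let $U=\{t:|P_B(t)|\ge k\}$. For $t\in U$, let $X_t=P_A(t)\setminus P_B(t)$, and note that $|X_t|<D(t)$. Let $\rho_{jt}(u)$ stand for the variable $p_t(u)$ if $u\in Z_t(v_j)$, and for the variable $z_{jt}(u)$ otherwise. Define the linear function
\[
\lambda_t=\sum_{u\notin Z_t(m_t)}\Big(\frac{39}{40}\,p_t(u)-\frac1{D(t)}\sum_{j\in X_t}\rho_{jt}(u)\Big).
\]
Each round calls \textsc{partial-cover}, and uses its dual solution $y$ to test the inequality
\begin{equation}\label{eq:cutB}
\sum_{t\in U}y_t\lambda_t\le2\alpha\,(\cost(A)+L).
\end{equation}
Algorithm~\ref{alg:round} summarizes the procedure.

\begin{algorithm}[ht]
\caption{\textsc{round-or-cut}$(p,z,L)$}\label{alg:round}
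\begin{algorithmic}[1]
\STATE Make the initial checks; if one fails, return a violated inequality
\STATE Compute $M$ and $A$; if \eqref{eq:cutA} is violated, return it
\STATE $B\leftarrow A$
\WHILE{$U=\{t:|P_B(t)|\ge k\}$ is nonempty}
\STATE If $|P_B(t)|<\Delta(t)$ for some $t\in U$, return the inequality $\lambda_t\le0$ \label{st:small}
\STATE $(y,B')\leftarrow\textsc{partial-cover}(B,U,d)$
\STATE If \eqref{eq:cutB} is violated, return it
\STATE $B\leftarrow B'$
\ENDWHILE
\RETURN $B$
\end{algorithmic}
\end{algorithm}

\subsection{Analysis}

The purpose of Step 1 is to keep a constant amount of mass outside any two zones.

\begin{lemma}\label{lem:zones}
We have $\cost(M)\le50L$. Moreover, $p_t(Z_t(v)\cup Z_t(v'))\le9/10$ for all times $t$ and all vertices $v,v'$.
\end{lemma}

\begin{proof}
Moving a measure $\mu\le p_{t-1}$ along an optimal transport from $p_{t-1}$ to $p_t$ shows that $\Phi_t(v)\le\Phi_{t-1}(v)+\theta_t$. By the choice of $b_t$,
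\[
\Phi_t(b_t)+\dist(b_t,b_{t-1})/50\le\Phi_t(b_{t-1})\le\Phi_{t-1}(b_{t-1})+\theta_t .
\]
Since $\Phi_0(o)=0$, summing over $t$ gives the first claim.

For the second claim, fix $t$ and let $\mu$ attain $\Phi_t(b_t)$. The zone of $b_t$ is empty, so consider a zone $Z=Z_t(v)$ with $r=\dist(b_t,v)>0$. The choice of $b_t$ and the triangle inequality give
\[
\Phi_t(b_t)\le\Phi_t(v)+r/50 .
\]
The points of $Z$ are within $r/10$ of $v$, and at least $9r/10$ from $b_t$. Using $\mu$ in the definition of $\Phi_t(v)$, we obtain
\[
\Phi_t(v)\le\Phi_t(b_t)-\tfrac45\,r\,\mu(Z)+r\big(\tfrac25-\mu(Z)\big).
\]
Together, these two inequalities yield $\mu(Z)\le7/30$. If in addition $p_t(Z)\ge2/5$, then $\Phi_t(v)\le r/25$. In that case $\frac9{10}r\,\mu(Z)\le\Phi_t(b_t)\le3r/50$, and so $\mu(Z)\le2/30$.

Now take two zones. If both have $p_t$-mass less than $2/5$, we are done. Otherwise their union has $\mu$-mass at most $9/30$. Then $\mu$, and hence $p_t$, has mass at least $2/5-9/30=1/10$ outside the union.
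\end{proof}

\begin{lemma}\label{lem:base}
The sequence $A$ is an extension of $M$, and the given point has $\zeta_{jt}<1/20$ whenever $j\in P_A(t)$. Inequality \eqref{eq:cutA} is valid for $K_L$. If the given point satisfies it, then $\cost(A)\le(50+4080\alpha)L$.
\end{lemma}

\begin{proof}
By induction on the order of the edges, each edge $e$ with $t\in T_e$ is connected to $M_t$ within $A_t$. So $A$ is an extension of $M$. If $j$ has a window, then either $\pi_j$ has no edges or $T_e$ meets the window for the last edge $e$ of $\pi_j$. In both cases $A$ serves $j$ by time $\delta_j$. This gives the claim about $\zeta_{jt}$.

Let $W$ be feasible and of cost at most $L$. Apply Lemma~\ref{lem:shadow} with $M$ in the role of $A$, and let $F$ be the resulting extension. Suppose that the vector of $W$ has $\zeta_{j,\delta_j}=1$ for $j=j(e,t)$. By part (i), $F$ serves $j$ at a time $s$ in its window. Then $F_s$ contains $\pi_j$, and so $e$ lies in $F_s$ but not in $M_s$.

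For a fixed directed edge $e$, a time $s$ lies in the windows of at most two requests $j(e,t)$, because each such window contains no other point of $T_e$. Counting both directions, each edge of $F_s\setminus M_s$ is thus used for at most four terms of \eqref{eq:cutA}. So the left-hand side is at most four times the extra cost of $F$, which proves validity.

At the given point, every $\zeta$ in \eqref{eq:cutA} is at least $1/20$. If the inequality holds, then $\cost(A)-\cost(M)\le80\alpha(\cost(M)+L)\le4080\alpha L$.
\end{proof}

\begin{lemma}\label{lem:cuts}
In every round, the given point has $\lambda_t\ge1/40$ for all $t\in U$. Inequality \eqref{eq:cutB} is valid for $K_L$, and so is any inequality returned in line~\ref{st:small}.
\end{lemma}

\begin{proof}
Let $\beta$ be the $p_t$-mass outside $Z_t(m_t)$. By Lemma~\ref{lem:zones}, $\beta\ge1/10$, and $Z_t(v_j)\setminus Z_t(m_t)$ has mass at most $\beta-1/10$ for each $j$. For $j\in X_t\subseteq P_A(t)$, Lemma~\ref{lem:base} then gives
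\[
\sum_{u\notin Z_t(m_t)}\rho_{jt}(u)\le\beta-\tfrac1{10}+\zeta_{jt}\le\beta-\tfrac1{20}.
\]
Since $|X_t|<D(t)$, we conclude that $\lambda_t\ge\frac{39}{40}\beta-(\beta-\frac1{20})\ge\frac1{40}$.

Now evaluate $\lambda_t$ at the vector of a feasible schedule $W$ of cost at most $L$. The value is $0$ if $w_t\in Z_t(m_t)$. Otherwise it is $(D(t)-2\Delta(t)-x)/D(t)$, where $x$ is the number of requests of $X_t$ that $W$ reaches at time $t$. In particular, $\lambda_t\le1$.

Let $F$ be the extension of $A$ that Lemma~\ref{lem:shadow} gives for $W$. If $\lambda_t>0$, then part (ii) applies with $X=X_t$. So $F$ serves at least $\Delta(t)$ requests of $P_B(t)$ by time $t$. This is impossible when $|P_B(t)|<\Delta(t)$, which proves the claim about line~\ref{st:small}.

If the round passes that line, then $d(t)\le|P_B(t)|$ on $U$, as \textsc{partial-cover} requires. The union of $F$ and $B$ is an extension of $B$ with extra cost at most $\alpha(\cost(A)+L)$. Its gain is at least $\Delta(t)\ge16d(t)$ at every $t\in U$ with $\lambda_t>0$. Lemma~\ref{lem:dual} now gives \eqref{eq:cutB}.
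\end{proof}

\begin{lemma}\label{lem:round}
Algorithm~\ref{alg:round} runs in polynomial time. It returns either an inequality that is valid for $K_L$ and violated by $(p,z)$, or a feasible schedule of cost $O(L)$.
\end{lemma}

\begin{proof}
The claim about inequalities follows from Lemmas~\ref{lem:base} and~\ref{lem:cuts}. By Lemma~\ref{lem:gain}, a completed round adds at least $d(t)/4\ge D(t)/10240$ requests to $X_t$ for each $t\in U$. A time leaves $U$ for good once $|X_t|\ge D(t)$, so there are at most $10240$ rounds.

In a completed round, \eqref{eq:cutB} holds and each $\lambda_t$ is at least $1/40$. Hence $\sum_ty_t\le80\alpha(\cost(A)+L)$. By Lemma~\ref{lem:primal}, the schedule returned costs at most
\[
\cost(A)+10240\cdot14\cdot80\,\alpha\,(\cost(A)+L),
\]
which is $O(L)$ by Lemma~\ref{lem:base}.
\end{proof}

It remains to find a point on which the procedure returns a schedule.

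\begin{theorem}\label{thm:main}
The reordering buffer problem on tree metrics has a deterministic polynomial-time $O(1)$-approximation algorithm. The constant does not depend on the tree, on $n$, or on $k$.
\end{theorem}

\begin{proof}
We use the ellipsoid method in the following form \cite[Chapter 6]{GLS}. Given the dimension of a rational polyhedron, a bound on the encoding length of its defining inequalities, and a strong separation oracle, one can decide in oracle-polynomial time whether the polyhedron is empty. The polytope $K_L$ has 0-1 vertices, so a polynomial bound of this kind is available.

Run this method on $K_L$ with Algorithm~\ref{alg:round} as the oracle, and stop as soon as a schedule is returned. The inequalities that the oracle produces have length polynomial in that of the instance and of $L$. Suppose that no schedule is returned. Then all answers are correct both for $K_L$ and for the empty set, so the method cannot distinguish the two, and $K_L$ is empty.

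We saw in the introduction that $K_L$ is nonempty for $L\ge\opt$. Trying $L=0,1,2,4,\ldots$ in turn therefore yields a schedule for some $L\le2\,\opt$. By Lemma~\ref{lem:round} and \eqref{eq:convert}, it gives a solution of cost $O(\opt)$.
\end{proof}

\section{Switching costs and general metrics}\label{sec:other}

Points on a line form a tree metric, so Theorem~\ref{thm:main} applies to them directly. In the problem with non-uniform switching costs, each request has a color $c$ of positive integer weight $w_c$. Each maximal block of color $c$ in the output order costs $w_c$.

\begin{theorem}
The reordering buffer problem with non-uniform switching costs has a deterministic polynomial-time $O(1)$-approximation algorithm. On arbitrary metrics with $N$ points, the problem has a randomized polynomial-time algorithm of expected cost $O(\log N)\cdot\opt$.
\end{theorem}

\begin{proof}
For the first claim, take a star with center $o$ and one leaf at distance $w_c$ for each color $c$. The length of the route of any ordering lies between its switching cost and twice that cost. Now apply Theorem~\ref{thm:main}.

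For the second claim, we use the theorem of Fakcharoenphol, Rao, \& Talwar \cite{FRT}. One can sample in polynomial time a tree containing the $N$ points, in which no distance shrinks and each distance grows by a factor of $O(\log N)$ in expectation. The set of legal orderings does not depend on the metric. So the optimum on the tree has expectation $O(\log N)\cdot\opt$, and the ordering found by Theorem~\ref{thm:main} costs no more in the original metric than it does on the tree.
\end{proof}

\section{Conclusions and Open Problems}

We have shown that residual demands and a primal-dual covering procedure give a constant-factor approximation for reordering buffers on every tree, with no extra buffer space. The ratio that our proof gives is of the order of $10^{18}$, so for the uniform metric the algorithms of \cite{AR,IM14} remain far better. A small constant for trees, or an algorithm that avoids the ellipsoid method, would be of interest even for weighted stars. We also do not know whether general metrics admit a constant ratio. Lemma~\ref{lem:zones} uses only the triangle inequality and the cost of transport, but Lemma~\ref{lem:decompose} and Step 2 depend on paths being unique.

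\end{document}
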